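\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\ten}{\otimes}
\newcommand{\ra}{\rightarrow}
\newcommand{\iso}{\stackrel{_\sim}{\rightarrow}}
\newcommand{\op}{^{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\RHom}{\opname{RHom}}
\newcommand{\Aut}{\opname{Aut}}
\newcommand{\Fun}{\opname{Fun}}
\newcommand{\Map}{\opname{Map}}
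\newcommand{\Mor}{\opname{Mor}}
\newcommand{\per}{\opname{per}}
\newcommand{\tr}{\opname{tr}}
\newcommand{\ch}{\opname{ch}}

\begin{document}

\title{Hochschild homology and Cartan determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cartan determinant conjecture over algebraically closed fields
of characteristic two, by interpreting the sign of the determinant as the
action of the center of the braid group on an iterated trace of the derived
category. In the other characteristics, we prove it for the algebras which are
derived equivalent to their opposite.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite-dimensional algebra of finite global dimension over an
algebraically closed field $k$. Eilenberg \cite{Eilenberg} observed in 1954
that the determinant of its Cartan matrix is $1$ or $-1$. The {\em Cartan
determinant conjecture} states that it is always $1$. This is known in global
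dimension two \cite{Zacharia} and for positively graded \cite{Wilson}, serial
\cite{BFVZ}, quasi-hereditary \cite{BurgessFuller} and cellular
\cite{KoenigXi} algebras. It was recently proved for representation-finite
algebras \cite{Enomoto} \cite{ChenGuo}. Each of these results restricts the
structure of $A$. We will show that {\em if $k$ has characteristic two, the
conjecture holds for every $A$}. In fact, we prove a statement about smooth
and proper dg algebras, which can be seen as a relative of Stickelberger's
congruence for discriminants.

Our starting point is Keller's description \cite{Keller04} of Hochschild
cohomology, obtained by evaluating the derived Picard group of $A$ on
commutative dg rings. We evaluate it on the ring spectrum of functions on the
double loop space of $\opname{Spec} k$. Over this ring, the derived category
of $A$ has two tautological commuting autoequivalences. Their iterated trace
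is an invariant of a framed torus, so that the braid group on three strands
acts on its trivializations. Hochschild homology provides a trivialization
which is fixed by a Dehn twist. The center of the braid group moves it by the
Hopf element $\eta$ if the Cartan determinant is $-1$. A computation in
topological Hochschild homology shows that these two facts are incompatible.

The iterated trace is the secondary Chern character of To\"en--Vezzosi
\cite{ToenVezzosi} and Hoyois--Scherotzke--Sibilla \cite{HSS}. Its modular
symmetry was studied by Ben-Zvi--Nadler \cite{BenZviNadler} and
Ayala--Francis--Howard \cite{AFH}. The idea of detecting stable homotopy
classes in the fixed points of iterated topological Hochschild homology goes
back to Rognes, {\em cf.} \cite{Veen}. We use the cobordism hypothesis in
dimensions one and two, as stated by Lurie \cite{Lurie}; its proof is given
there in the form of a detailed sketch.

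We do not settle the conjecture in the other characteristics, where $\eta$
vanishes in the rings that we use. There, we obtain it for algebras with good
reduction at $2$ and for algebras derived equivalent to their opposite.

\section{Reminder on the Cartan matrix}\label{Cartan}

Let $k$ be a field and $A$ a dg $k$-algebra. We write $\per A$ for the category
of perfect right dg modules. Recall that $A$ is {\em proper} if it is perfect
over $k$ and {\em smooth} if it is perfect over $A\op\ten A$. If $A$ is proper,
the {\em Euler form} on $K_0(\per A)$ is given by
\[
\chi(P,Q)=\sum_i (-1)^i \dim \Hom(P,Q[i]).
\]
Each perfect module $P$ has a {\em Chern character} $\ch(P)\in HH_0(A)$. It is
the image of $1\in HH_0(k)$ under the map induced by $?\ten_k P$.

Now suppose that $A$ is a finite-dimensional algebra. It is {\em split} if its
simple modules have endomorphism ring $k$; this is automatic if $k$ is
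algebraically closed. Let $P_1,\ldots,P_n$ represent the indecomposable
projective modules. For split $A$, the {\em Cartan matrix} is
$C=(\chi(P_i,P_j))$. If moreover $A$ has finite global dimension, then both the
$P_i$ and the simple modules form bases of $K_0(\per A)$, and therefore
$\det C=\pm 1$. In this case $A$ is smooth and proper, and we have the

\begin{theorem}[{\cite[2.5]{Keller98}}]
The classes $\ch(P_1),\ldots,\ch(P_n)$ form a basis of $HH_*(A)$.
\end{theorem}

\section{Reminder on traces}

From now on, categories are $(\infty,1)$-categories, $2$-categories are
$(\infty,2)$-categories, and commutative ring spectra are $E_\infty$-rings.
Naturality is meant in the homotopy coherent sense. We write $\Sph$ for the
sphere spectrum and $\eta$ for the generator of $\pi_1\Sph=\Z/2$. If $\cc$ is
symmetric monoidal, $\Omega\cc$ denotes the endomorphisms of its unit. If $F$
is an oriented circle, $\bar F$ is the same circle with the other orientation.
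To be natural in $F$ is to be equivariant for rotations.

\subsection{Traces along a circle}\label{Traces}
Let $\cd$ be a symmetric monoidal category, $B$ an oriented circle and $V$ a
local system on $B$ of dualizable objects of $\cd$. Then $V$ extends uniquely
to a symmetric monoidal functor on the category of oriented one-dimensional
bordisms over $B$. Its value on $B$ itself is the trace of the monodromy,
$\tr_B(V)\in\Omega\cd$. Reversing all orientations, we obtain an equivalence
\begin{equation}\label{Reversal}
\tr_{\bar B}(V^\vee)\iso \tr_B(V).
\end{equation}
Both are natural in $\cd$, $B$ and $V$, {\em cf.} \cite{Lurie}
\cite{ToenVezzosi}.

On constant local systems of finite spectra, the trace is additive: it comes
from the usual map of ring spectra $K(\Sph)\ra\Sph^{hS^1}$ \cite{ToenVezzosi}
\cite{HSS}. An element $C$ of $GL_n(\Z)=\pi_0\Aut(\Sph^{\oplus n})$ thus yields
a loop $\delta(C)\in\pi_1(\Sph^{hS^1})$.

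\begin{lemma} If $n\geq 3$ and $\det C=(-1)^\eps$, then $\delta(C)=\eps\eta$.
\end{lemma}

\begin{proof} The map $\delta$ is a homomorphism to an abelian group, so it
factors through the determinant. By additivity, its restriction to permutation
matrices is induced by the canonical map from the groupoid of finite sets to
$\Omega^\infty\Sph$. This map takes a transposition to $\eta$.
\end{proof}

\subsection{Functoriality}\label{Functoriality}
Let $\cc$ be a symmetric monoidal $2$-category. Let $\cc^{adj}$ be the
category whose objects are the dualizable objects of $\cc$ and whose morphisms
are the $1$-morphisms $f$ having a right adjoint $f^R$. Duality is a covariant
involution of $\cc^{adj}$, which takes $f$ to $(f^R)^\vee$. By
\cite[Sect.~2]{HSS}, the trace along an oriented circle $F$ extends to a
symmetric monoidal functor
\[
\tr_F:\Fun(F,\cc^{adj})\ra\Omega\cc,
\]
natural in $\cc$ and $F$. It is constructed by extending a morphism $f$ of local
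systems to an oplax transformation of functors on the bordism category
({\em cf.} also \cite{JFS}). The component of this transformation at a
negatively oriented point is $(f^R)^\vee$. Hence the equivalence
$\tr_{\bar F}(L)\iso\tr_F(L^\vee)$ is natural for these morphisms as well.

Suppose that the values of $L$ are $2$-dualizable. Then its evaluation and
coevaluation have right adjoints, so $L^\vee$ is dual to $L$ in
$\Fun(F,\cc^{adj})$. Thus $\tr_F(L)$ is dualizable and we obtain an
equivalence, natural in $\cc$ and $F$,
\begin{equation}\label{Mukai}
\tr_{\bar F}(L)\iso\tr_F(L^\vee)\iso\tr_F(L)^\vee .
\end{equation}

\subsection{The tautological local system}\label{Tautological}
For a commutative ring spectrum $R$, let $\Mor(R)$ be the symmetric monoidal
$2$-category of compactly generated stable $R$-linear categories and colimit
preserving $R$-linear functors. It is functorial in $R$. The category
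$\Omega\Mor(R)$ is that of $R$-modules, and $\Omega^2\Mor(R)=\Omega^\infty R$.
The derived category $\cd A$ of a smooth and proper dg $k$-algebra is
$2$-dualizable in $\Mor(k)$, with dual $\cd(A\op)$.

For a space $Y$, let $k\ten Y$ be the colimit, in commutative ring spectra, of
the constant diagram on $Y$ with value $k$. For example, $k\ten S^1=THH(k)$.
Each point of $Y$ gives a morphism $k\ra k\ten Y$. Extending the scalars of
$\cd A$ along these morphisms, we obtain a local system $L_Y(A)$ on $Y$ of
$2$-dualizable objects of $\Mor(k\ten Y)$, natural in $Y$. Its monodromy takes
values in the derived Picard group of $A$ relative to $k\ten Y$.

For an oriented circle $F$, we put
\[
V_F(A)=\tr_F(L_F(A)).
\]
This is a perfect $k\ten F$-module, whose base change along $k\ten F\ra k$ is
the Hochschild complex of $A$. An object $P$ of $\per A$ is a morphism
$\cd k\ra\cd A$ in $\Mor(k)^{adj}$ and so gives a map
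$V_F(P):k\ten F\ra V_F(A)$, natural in $F$, which lifts $\ch(P)$. It is
additive in $P$ \cite[Sect.~3]{HSS}. In particular, for $A=k$, it is homotopic,
naturally in $F$, to multiplication by the Euler characteristic of $P$.

\subsection{The cobordism hypothesis in dimension two}\label{Cobordism}
Let $\cb(Y)$ be the $2$-category of framed bordisms of dimension at most two
endowed with a map to the space $Y$. Thus $\Omega^2\cb(Y)$ is the moduli space
of closed framed surfaces with a map to $Y$. The positively framed points form
a local system $L^u$ on $Y$ with values in $\cb(Y)$.

\begin{theorem}[{\cite[2.4.18]{Lurie}}] For each symmetric monoidal
$2$-category $\cc$, evaluation on $L^u$ is an equivalence from the space of
symmetric monoidal functors $\cb(Y)\ra\cc$ to the space of local systems on $Y$
of $2$-dualizable objects of $\cc$.
\end{theorem}

\section{The sign of the Cartan determinant}\label{MainResult}

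\begin{theorem} Let $k$ be a field of characteristic $2$ and $A$ a smooth and
proper dg $k$-algebra. Let $P_1,\ldots,P_n$ be perfect modules whose Chern
characters form a basis of $HH_*(A)$. If the matrix $C=(\chi(P_i,P_j))$ is
invertible over $\Z$, then $\det C=1$.
\end{theorem}

\begin{corollary} Let $k$ be a field of characteristic $2$.
\begin{itemize}
\item[a)] Each split finite-dimensional $k$-algebra of finite global dimension
has Cartan determinant $1$.
\item[b)] Let $B$ be a smooth and proper dg $k$-algebra such that $\per B$ has
a full exceptional collection. Then the Euler form of each admissible
subcategory of $\per B$ has determinant $1$.
\item[c)] Let $\co$ be a complete discrete valuation ring with residue field
$k$ and fraction field $K$. Let $A$ be an $\co$-algebra, free of finite rank as
a module, such that $A\ten k$ is split of finite global dimension. Then
$A\ten K$ has finite global dimension and Cartan determinant $1$.
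\end{itemize}
\end{corollary}

\begin{proof} Part a) follows from section~\ref{Cartan}. In b), the subcategory
is of the form $\per A$ with $A$ smooth and proper. The map
$K_0(\per A)\ten k\ra HH_*(A)$ is a direct summand of the corresponding map for
$B$, hence bijective. The Euler form of $A$ is a diagonal block in a block
triangular unimodular form. So the theorem applies to a basis of $K_0(\per A)$.

In c), lift the indecomposable projectives of $A\ten k$ to modules $e_iA$. The
minimal projective resolution of the bimodule $A$ reduces to that of
$A\ten k$. So it is finite, and its terms are sums of bimodules $Ae_i\ten e_jA$.
Therefore $A\ten K$ has finite global dimension and the $e_iA\ten K$ generate
its Grothendieck group. Their Gram matrix for the Euler form is the Cartan
matrix of $A\ten k$. By a), they form a basis and the Euler form has determinant
$1$. This determinant is the product of the Cartan determinant of $A\ten K$ and
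the dimensions of the endomorphism rings of its simple modules.
\end{proof}

The theorem is proved in section~\ref{Proof}. In section~\ref{Opposite}, we use
a simpler variant of the argument to prove the

\begin{proposition} Let $k$ be any field and $A$ a split finite-dimensional
$k$-algebra of finite global dimension. If $A$ is $k$-linearly derived
equivalent to $A\op$, then its Cartan determinant is $1$.
\end{proposition}

\section{Proof of the main theorem}\label{Proof}

\subsection{Outline of the proof}\label{Outline}
The hypotheses are preserved under field extensions and under replacing $A$ by
$A\times k$. So we assume that $k$ is algebraically closed and that $n\geq 3$.
We write $\det C=(-1)^\eps$. We will compare $A$ with the algebra $A_0=k^n$,
endowed with its $n$ simple modules, whose matrix is the identity.

Let $G=\R^2/\Z^2$ and let $a$ and $b$ be its two coordinate circles. Let
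$\sigma\in SL_2(\Z)$ be the Dehn twist $(x,y)\mapsto(x+y,y)$, which fixes $a$
pointwise. The affine group $G\rtimes SL_2(\Z)$ acts on the space $G$ and hence
on the ring spectrum $\Lambda=k\ten G$. Therefore $SL_2(\Z)$ acts on
\[
M=\pi_1\big((\tau_{\leq 5}\Lambda)^{hG}\big).
\]
In \ref{Ring} and \ref{Hopf}, we compute $M$ and show that the image of $\eta$
in $M$ does not vanish. In \ref{Circle} -- \ref{Modular}, we construct an
action of the braid group on an $M$-torsor, in which a lift of $\sigma$ has a
fixed point and a central element moves this point by $\eps\eta$. In
\ref{End}, we deduce from the braid relation that the center acts trivially.

\subsection{The group $M$}\label{Ring}
By B\"okstedt's theorem, $\pi_*THH(k)=k[\mu]$ with $\mu$ of degree $2$
\cite{HesselholtMadsen}. We choose for $\mu$ the image of the generator of
$\pi_2THH(\F_2)$. The inclusions of $a$ and $b$ give classes $\mu_a$ and
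$\mu_b$ in $\pi_2\Lambda$. The translations along $a$ and $b$ give operators
$\partial_a$ and $\partial_b$ of degree $1$ on the homotopy groups of each
spectrum with $G$-action. They satisfy the Leibniz rule up to multiples of
$\eta$, and $\eta$ acts by zero on $\pi_*\Lambda$ since $\Lambda$ is a
$k$-module. We have $H^*(BG,\Z)=\Z[t_a,t_b]$, where $t_a$ and $t_b$ are the
Chern classes of the projections onto $a$ and $b$. In a homotopy fixed point
spectral sequence, we have $d_2=t_a\partial_a+t_b\partial_b$, up to sign and up
to multiples of $\eta$.

\begin{lemma}
\begin{itemize}
\item[a)] The $k[\mu_a,\mu_b]$-module $\pi_*\Lambda$ is free on $1$ and
$\nu=\partial_b\mu_a$. We have $\partial_a\mu_b=\nu$ and
$\partial_a\mu_a=\partial_b\mu_b=0$.
\item[b)] The group $M$ is the quotient of $H^4(BG,\pi_5\Lambda)$ by the
$k$-subspace spanned by
\[
t_a(t_a\mu_a+t_b\mu_b)\nu \quad\mbox{and}\quad t_b(t_a\mu_a+t_b\mu_b)\nu .
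\]
\item[c)] We have $2M=0$, and $\sigma^2$ acts trivially on $M$.
\end{itemize}
\end{lemma}

\begin{proof} a) The cofiber of multiplication by $\mu_b$ on $\Lambda$ is
$\Lambda\ten_{k\ten b}k$. This is the Hochschild homology of $k\ten a$ relative
to $k$. As an associative $k$-algebra, $k\ten a$ is free on $\mu_a$. So the
homotopy of the cofiber is the free $k[\mu_a]$-module on $1$ and
$\partial_b\mu_a$. All these classes lift to $\Lambda$. Hence $\mu_b$ acts
injectively and the first claim follows. The classes $\partial_a\mu_a$ and
$\partial_b\mu_b$ come from $\pi_3THH(k)=0$. By symmetry, $\partial_a\mu_b$ is
nonzero. Like $\nu$, it comes from $\pi_3(\F_2\ten G)$, which has only one
nonzero element by the same computation.

b) In the spectral sequence for $\tau_{\leq 5}\Lambda$, the terms of total
degree $1$ are $H^2(BG,\pi_3)$ and $H^4(BG,\pi_5)$. Those of total degree $2$
are $H^0(BG,\pi_2)$ and $H^2(BG,\pi_4)$. We have $d_2\mu_a=t_b\nu$ and
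$d_2\mu_b=t_a\nu$, so $d_2$ maps $H^0(BG,\pi_2)$ bijectively onto
$H^2(BG,\pi_3)$. Moreover
\[
d_2(\mu_a^2)=d_2(\mu_b^2)=0, \qquad d_2(\mu_a\mu_b)=(t_a\mu_a+t_b\mu_b)\nu .
\]
There is no room for other differentials to or from $H^4(BG,\pi_5)$.

c) The first claim follows from b). The twist $\sigma$ acts $k$-linearly on
$\pi_*\Lambda$ and preserves the subring $\pi_*(\F_2\ten G)$. So it fixes $\nu$
and preserves the $\F_2$-plane spanned by $\mu_a$ and $\mu_b$. Since it fixes
$\mu_a$, its square acts trivially on this plane and hence on $\pi_5\Lambda$.
It also acts trivially on $H^*(BG,\F_2)$.
\end{proof}

\subsection{The Hopf element}\label{Hopf}

\begin{proposition} The image of $\eta$ in $M$ is the class of
$t_at_b(\mu_a+\mu_b)\nu$. It is not zero.
\end{proposition}

\begin{proof} A nonzero combination of the two relations in lemma~\ref{Ring}~b)
involves $t_a^2\mu_a\nu$ or $t_b^2\mu_b\nu$. So the second claim follows from
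the first.

To prove the first, we obtain $\eta$ from $2$ by a power operation. Write
$D_2X=(X\ten X)_{hC_2}$. The composition
\[
\Sigma^\infty_+\RP^\infty=D_2\Sph\xrightarrow{D_2(2)}D_2\Sph\ra\Sph
\]
classifies the set $\{1,2\}^2$ with the involution exchanging the factors. This
involution is a transposition. So the composition restricts to $\eta$ on the
summand $\Sigma^\infty\RP^1$.

For a space $Y$, let $N(Y)$ be the cofiber of $\Sigma^\infty_+Y\ra\Sph$ and
$x:\Sph\ra N(Y)$ the canonical map. A nullhomotopy of $2:\Sph\ra\F_2$ yields a
map $j:N(Y)\ra k\ten Y$, natural in $Y$, such that $jx=2$. For $Y=S^1$, the
spectrum $N(Y)$ is a $2$-sphere and $j$ represents $\mu$. Indeed, $j$ factors
through $THH(\F_2)$, and it is nonzero on $\pi_2$ because $2$ is detected by
$t\mu$ in $THH(\F_2)^{hS^1}$ \cite[IV.4]{NikolausScholze}.

Put $N=N(G)$. If we forget the action of $G$, it is a sum of three spheres,
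given by the classes $\iota_a,\iota_b\in\pi_2N$ of the two circles and by
$\iota=\partial_b\iota_a\in\pi_3N$. The map $j$ takes them to $\mu_a$, $\mu_b$
and $\nu$. Modulo torsion, we have $\partial_a\iota_b=-\iota$ and
$\partial_a\iota_a=\partial_b\iota_b=0$.

The spectrum $D_2N$ has no homotopy below degree $4$, and $\pi_4D_2N$ is free
on $\iota_a^2$, $\iota_a\iota_b$ and $\iota_b^2$. The group $\pi_5D_2N$ is the
sum of the free group on $\iota_a\iota$ and $\iota_b\iota$ and of a finite
group. The latter is generated by $\eta\,\iota_a\iota_b$ and by two copies of
$\pi_5D_2(\Sigma^2\Sph)$, coming from $a$ and $b$. The equivariant map
$D_2N\ra D_2\Lambda\ra\Lambda$ kills this finite group, because $\eta$ acts by
zero on $\pi_*\Lambda$ and $\pi_5THH(k)=0$. Let $Q$ be the spectrum with
$G$-action obtained from $\tau_{\leq5}D_2N$ by dividing $\pi_5$ by its torsion
subgroup. We get an equivariant map $Q\ra\tau_{\leq5}\Lambda$. The map $D_2(x)$
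induces
\[
p:\Sigma^\infty\RP^2\ra Q^{hG},
\]
and the restriction of $p$ to $\RP^1$ is sent to $\eta\in M$.

Consider the free abelian groups $U=H^2(BG,\pi_4Q)$ and $W=H^4(BG,\pi_5Q)$. The
cohomology of $BG$ lies in even degrees. So the truncation of $Q^{hG}$ to the
degrees $1$ and $2$ is given by the complex $d_2:U\ra W$. Hence $p$ is
represented by a pair $(y,w)\in U\times W$ with $d_2y=2w$. The restriction of
$p$ to $\RP^1$ is the class of $w$. The class of $y$ in $U/2=H^2(\RP^2,U)$ is
that of the composition of $p$ with the projection from $Q$ to its bottom
Postnikov section. By the Leibniz rule, we have
\begin{equation}\label{Differentials}
d_2(\iota_a^2)=2t_b\,\iota_a\iota,\qquad
d_2(\iota_b^2)=-2t_a\,\iota_b\iota,\qquad
d_2(\iota_a\iota_b)=t_b\,\iota_b\iota-t_a\,\iota_a\iota .
\end{equation}

Let us determine $y$ modulo $2$. The projection $G\ra a$ maps $N$ to the
representation sphere $N(a)$ of the character $L$ with Chern class $t_a$. It
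extracts the coefficient of $\iota_a^2$, and it takes $x$ to the zero section.
The Thom class of $D_2N(a)$ pulls back under $D_2(x)$ to the Euler class of the
bundle $L\oplus(L\ten\mathrm{sign})$ on $BG\times\RP^\infty$. This Euler class
is $t_a^2+t_ac$, where $c$ generates $H^2(\RP^\infty,\Z)$. So the coefficient
of $\iota_a^2$ in $y$ is $t_a$ modulo $2$. Similarly, that of $\iota_b^2$ is
$t_b$. Since $d_2y$ is divisible by $2$, the formulas (\ref{Differentials})
show that the coefficient of $\iota_a\iota_b$ is even.

Adding $2y'$ to $y$ changes $w$ by $d_2y'$. So we may assume that
$y=t_a\iota_a^2+t_b\iota_b^2$. Then $w=t_at_b(\iota_a-\iota_b)\iota$, and its
image in $M$ is as claimed.
\end{proof}

\subsection{The Cartan matrix as a pairing on the circle}\label{Circle}
Let $F$ be an oriented circle. The maps $V_F(P_i)$ of \ref{Tautological} define
a map
\[
\beta_F:(k\ten F)^{\oplus n}\ra V_F(A),
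\]
natural in $F$.

\begin{lemma}
\begin{itemize}
\item[a)] The map $\beta_F$ is an equivalence.
\item[b)] Use $\beta_{\bar F}$ and the dual of $\beta_F$ to view the
equivalence $V_{\bar F}(A)\iso V_F(A)^\vee$ of (\ref{Mukai}) as an automorphism
of $(k\ten F)^{\oplus n}$. Then it is homotopic, naturally in $F$, to the base
change of the automorphism of $\Sph^{\oplus n}$ given by $C$ (up to
transposition).
\end{itemize}
\end{lemma}

\begin{proof} a) The cofiber of $\beta_F$ is a perfect module over the
connective ring $k\ten F$, whose $\pi_0$ is $k$. Its base change to $k$
vanishes, because the $\ch(P_i)$ form a basis of $HH_*(A)$. So it has no lowest
nonzero homotopy group, and it is zero.

b) Up to natural homotopy, a natural endomorphism of $(k\ten F)^{\oplus n}$ is a
matrix over $\pi_0(THH(k)^{hS^1})$. We compute its entries. The duality of
\ref{Functoriality} takes the morphism $P_i:\cd k\ra\cd A$ to
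$P_i^\vee=\RHom_A(P_i,A)$. So the first equivalence in (\ref{Mukai}) takes
$V_{\bar F}(P_i)$ to $V_F(P_i^\vee)$. The second one is obtained by applying
the symmetric monoidal functor $V_F$ to the evaluation
$\cd(A\op)\ten\cd A\ra\cd k$. The evaluation takes $(P_i^\vee,P_j)$ to
$\RHom_A(P_i,P_j)$. Thus the pairing of $V_{\bar F}(P_i)$ with $V_F(P_j)$ is
$V_F(\RHom_A(P_i,P_j))$. By \ref{Tautological}, this is the integer
$\chi(P_i,P_j)$.
\end{proof}

\subsection{Traces along a fibered torus}\label{Torus}
A {\em fibered torus} $\xi$ is a bundle $Y\ra B$ of oriented circles $Y_u$,
$u\in B$, over an oriented circle $B$. We write $\bar\xi$ for the same bundle
with the orientations of both the base and the fibers reversed. Let $L$ be a
local system on $Y$ of $2$-dualizable objects of a symmetric monoidal
$2$-category $\cc$. We put
\[
z_\xi(L)=\tr_B\big(u\mapsto\tr_{Y_u}(L)\big)\in\Omega^2\cc .
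\]
Applying (\ref{Mukai}) to the fibers and (\ref{Reversal}) to the base, we
obtain a path
\[
\theta:z_{\bar\xi}(L)\ra z_\xi(L).
\]
The point $z_\xi(L)$ and the path $\theta$ are natural in $\xi$, $\cc$ and $L$.

For $L=L_Y(A)$, we write $z_\xi(A)\in\Omega^\infty(k\ten Y)$. This is the trace
along $B$ of the local system
\[
u\mapsto V_{Y_u}(A)\ten_{k\ten Y_u}(k\ten Y).
\]
By lemma~\ref{Circle}~a), applied to $A$ and to $A_0$, the maps $\beta_{Y_u}$
identify the local systems for $A$ and for $A_0$ with the constant one of rank
$n$. We obtain a path
\[
\tau_\xi:z_\xi(A_0)\ra z_\xi(A),
\]
natural in $\xi$.

From now on, $\xi$ is the projection $G\ra b$. The group
$G\rtimes\langle\sigma\rangle$ acts on $\xi$, and the element $-1$ of
$SL_2(\Z)$ is an isomorphism from $\xi$ to $\bar\xi$. By naturality under $G$,
the above points and paths lift to $\Omega^\infty(\Lambda^{hG})$.

\begin{lemma} The paths $\tau_\xi\circ\theta$ and $\theta\circ\tau_{\bar\xi}$
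from $z_{\bar\xi}(A_0)$ to $z_\xi(A)$ differ by
$\eps\eta\in\pi_1(\Lambda^{hG})$.
\end{lemma}

\begin{proof} Trivialize all local systems using the maps $\beta$. By
lemma~\ref{Circle}~b), the equivalence (\ref{Mukai}) along the fibers then
becomes, $G$-equivariantly, the constant automorphism $C$ in the case of $A$
and the identity in the case of $A_0$. The equivalence (\ref{Reversal}) is
natural in the local system. So the two paths differ by the loop obtained by
applying the trace along the base to the automorphism $C$. This is the image of
$\delta(C)$, which is $\eps\eta$ by lemma~\ref{Traces}.
\end{proof}

\subsection{Modular invariance}\label{Modular}
Let $H=GL_2^+(\R)$, let $\tilde H$ be its universal cover, which is
contractible, and let $\Gamma$ be the preimage of $SL_2(\Z)$ in $\tilde H$.

\begin{proposition} There is an $M$-torsor $\ct$ with an affine action of
$\Gamma$, whose linear part is the action of $SL_2(\Z)$ on $M$, and there are
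an element $\tau\in\ct$, a lift $s\in\Gamma$ of $\sigma$ and a lift
$\gamma\in\Gamma$ of $-1$ such that
\[
s\tau=\tau \quad\mbox{and}\quad \gamma\tau=\tau+\eps\eta .
\]
\end{proposition}

\begin{proof} We first apply \ref{Torus} to the universal local system $L^u$
with values in $\cb(G)$. The traces along the fibers of $\xi$ are the fibers
themselves, with their maps to $G$. The trace of this loop of circles is its
mapping torus. So $z_\xi(L^u)$ is the surface $G$ with some framing and with
the identity map to $G$.

Let $Z\subset\Omega^2\cb(G)$ be the space of those framed surfaces whose map to
$G$ is a homotopy equivalence and which induce the same orientation on $G$ as
$z_\xi(L^u)$. It is a union of components, stable under $G\rtimes SL_2(\Z)$.
The diffeomorphism group of a torus is homotopy equivalent to its monoid of
homotopy equivalences \cite{EarleEells}. So $Z$ is equivariantly equivalent to
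the space $\Map(G,H)$ of framings of $G$ with the given orientation. Therefore
\[
Z^{hG}\simeq H,
\]
where $SL_2(\Z)$ acts by left multiplication.

By theorem~\ref{Cobordism}, the local systems $L_G(A)$ and $L_G(A_0)$ define
functors from $\cb(G)$ to $\Mor(\Lambda)$. They are equivariant under
$G\rtimes SL_2(\Z)$, since the local systems $L_Y$ are natural in $Y$. We apply
$\Omega^2$, restrict to $Z$, truncate and take homotopy fixed points under $G$.
This gives two $SL_2(\Z)$-equivariant maps
\[
\zeta,\ \zeta_0: H\ra X=\Omega^\infty\big((\tau_{\leq5}\Lambda)^{hG}\big).
\]

The point $z_\xi(L^u)$ is a homotopy fixed point of
$G\rtimes\langle\sigma\rangle$. So it defines a point $h\in H$ together with a
path from $\sigma h$ to $h$. The point $z_{\bar\xi}(L^u)$ defines $-h$, and
$\theta$ defines a path from $-h$ to $h$ in $H$. Choose a lift $\tilde h$ of
$h$ and lift the two paths to paths ending at $\tilde h$. They start at
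$s\tilde h$ and $\gamma\tilde h$, for unique lifts $s$ of $\sigma$ and $\gamma$
of $-1$. By naturality in $\cc$, the maps $\zeta$ and $\zeta_0$ take these
points and paths to the corresponding ones for $A$ and $A_0$.

Let $\ct$ be the set of homotopy classes of homotopies from $\zeta_0$ to
$\zeta$, both pulled back to $\tilde H$. Since $\tilde H$ is contractible, the
path $\tau_\xi$ from $\zeta_0(h)$ to $\zeta(h)$, placed at $\tilde h$, defines
an element $\tau$ of $\ct$, and $\ct$ is a torsor under $\pi_1X=M$. The group
$\Gamma$ acts on $\ct$ because both maps are equivariant. The naturality of
$\tau_\xi$ with respect to $\sigma$ means that $s\tau=\tau$. Its naturality
with respect to $-1$ means that $\gamma\tau$ is given by the path
$\tau_{\bar\xi}$, placed at $\gamma\tilde h$. We transport it to $\tilde h$
along $\theta$. By lemma~\ref{Torus}, the result is $\tau+\eps\eta$.
\end{proof}

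\subsection{Proof of the main result}\label{End}
The group $\Gamma$ is the braid group on three strands \cite[\S10]{Milnor}. It
has generators $s_1$ and $s_2$, subject to $s_1s_2s_1=s_2s_1s_2$, where $s_1$
lifts $\sigma$. Its center is generated by $\omega=(s_1s_2)^3$, which lifts
$-1$, and the kernel of $\Gamma\ra SL_2(\Z)$ is generated by $\omega^2$. Thus
$\gamma$ is a power of $\omega$, and $s=s_1\omega^{2m}$ for some integer $m$.
Put $s'=s_2\omega^{2m}$. Then $s'$ is conjugate to $s$ and we have
$ss's=s'ss'$.

The element $s^2$ fixes $\tau$, and its linear part is trivial by
lemma~\ref{Ring}~c). So $s^2$ acts trivially on $\ct$, and so does its
conjugate $s'^2$. It follows that
\[
\omega^{1+12m}=(ss')^3=(ss's)^2
\]
acts trivially on $\ct$. In particular, $-1$ acts trivially on $M$, so that
$\omega$ acts on $\ct$ by a translation. Since $2M=0$, the element $\omega^2$
acts trivially. As $1+12m$ is odd, $\omega$ itself acts trivially.

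Hence $\gamma\tau=\tau$. By proposition~\ref{Modular}, we get $\eps\eta=0$ in
$M$. By proposition~\ref{Hopf}, the integer $\eps$ is even. This means that
$\det C=1$. \qed

\section{Algebras derived equivalent to their opposite}\label{Opposite}

We prove the proposition of section~\ref{MainResult}. By the corollary, we may
assume that the characteristic of $k$ is not $2$. We may also assume that $A$
has $n\geq3$ simple modules. The argument replaces one of the two circles by
algebraic $K$-theory.

Let $\cd$ be the category whose objects are the $\per B$, for $B$ split of
finite global dimension, and whose morphisms are the exact $k$-linear functors.
It is symmetric monoidal, and $\ca=\per A$ is dualizable in it, with dual
$\per(A\op)$. By \cite{Rickard}, the hypothesis yields an equivalence
$\varphi:\ca^\vee\iso\ca$ in $\cd$.

For a dualizable object $V$ of a symmetric monoidal category, write $\dim V$
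for the trace of the constant local system $V$. An equivalence
$\varphi:V^\vee\iso V$, together with (\ref{Reversal}), defines a loop
\[
\lambda(\varphi):\dim V\iso\dim V^\vee\iso\dim V,
\]
which is natural for symmetric monoidal functors.

In our case, $\dim\ca$ is the Hochschild complex of $A$. Its homology has the
basis $\ch(P_i)$ by section~\ref{Cartan}. The first equivalence takes
$\ch(P_i)$ to $\ch(P_i^\vee)$, and the second takes this to
$\ch(\varphi P_i^\vee)$. Let $\Phi\in GL_n(\Z)$ be the matrix of the classes of
the $\varphi P_i^\vee$ in the basis $P_i$. Then the automorphism
$\lambda(\varphi)$ has determinant $\det\Phi\in k^\times$.

Connective $K$-theory is a lax symmetric monoidal functor from $\cd$ to
$K(k)$-modules \cite{BGT}. By resolution and d\'evissage, $K(\per B)$ is free
over $K(k)$ on the simple $B$-modules. Tensor products of simple modules over
split algebras are simple. So this functor is in fact symmetric monoidal. On
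endomorphisms of the unit, it induces the canonical map from perfect complexes
to $\Omega^\infty K(k)$, which takes an automorphism to its determinant in
$K_1(k)=k^\times$. Therefore
\[
\lambda(K(\varphi))=\det\Phi .
\]

We now compute the left hand side in the basis $P_i$ of $K(\ca)$. The pairing
between the $P_i^\vee$ and the $P_j$ is given by $C$. So the matrix $\Psi$ of
$K(\varphi):K(\ca)^\vee\ra K(\ca)$ has determinant $\det\Phi\cdot\det C$. The
loop $\lambda(K(\varphi))$ is the product of the image of $\delta(\Psi)$ and of
the loop $\lambda_n$ associated with the standard self-duality of
$K(k)^{\oplus n}$. The image of $\eta$ in $K_1(k)$ is $-1$. So
lemma~\ref{Traces} gives
\[
\det\Phi=\lambda_n\cdot\det\Phi\cdot\det C \quad\mbox{in } k^\times .
\]
The case $A=k^n$ shows that $\lambda_n=1$. Hence $\det C=1$ in $k$. Since
$\det C=\pm1$ and the characteristic is not $2$, we have $\det C=1$. \qed

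\end{document}
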